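\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Random valuations and Malcev's embedding problem}
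\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be an arbitrary normal subgroup of a free group $F$. We prove that every crossed product of a division ring with $F/[R,R]$ embeds in a division ring, in any characteristic. It follows that Malcev's embedding problem has a positive answer over every field for the groups $F/\gamma_c(R)$ with $c \ge 2$, and more generally for every torsion-free group $F/\mathfrak{V}(R)$ with $\mathfrak{V}$ a nontrivial solvable variety. The embedding comes from a rank function that measures the density of leading terms for random weights on the Cayley graph of $F/R$. We show that this density is an integer by averaging a local identity between Dieudonn\'e determinants.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is a question that goes back to Malcev:
\begin{quote}
\emph{For which torsion-free groups $\Gamma$ does the group algebra $k\Gamma$ over a field $k$ embed in a division ring?}
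\end{quote}

Malcev \cite{malcev} and Neumann \cite{neumann} constructed an embedding for bi-orderable groups. Embeddings also exist for torsion-free one-relator groups \cite{ll}, for torsion-free elementary amenable groups \cite{klm}, and for torsion-free virtually compact special groups \cite{fsp}. In characteristic zero, operator algebras give more. Linnell's method \cite{linnell} produces an embedding whenever the strong Atiyah conjecture holds, and Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jl} treated all locally indicable groups in this way.

In positive characteristic, torsion-freeness is now known to be insufficient. There are torsion-free groups whose group algebras have zero divisors \cite{openai,ivanov}. Even the absence of zero divisors is not enough: Mghirbi and Douglas \cite{md} found group algebras that are domains and embed in no division ring.

We consider the oldest way of covering an arbitrary group by a torsion-free one. Write $G = F/R$ with $F$ free. The \emph{free abelianized extension} $\Phi = F/[R,R]$ is torsion-free for every $G$ \cite{higman}, and so are the quotients $F/\gamma_c(R)$ by the later terms of the lower central series of $R$.

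The theorems above apply to these groups under hypotheses on $G$. If $G$ is elementary amenable or locally indicable, then so is $\Phi$. If $G$ is residually finite, then $\Phi$ is approximated by torsion-free virtually abelian groups, and $k\Phi$ embeds in an ultraproduct of division rings. In general, however, $\Phi$ inherits the difficulties of $G$. If $G$ contains $A_5$, then $\Phi$ contains a finitely generated virtually abelian group that is not solvable, so $\Phi$ is not left-orderable (see \cite{morris}). If $F$ is noncyclic and $R \neq 1$, then $R/[R,R]$ is its own centralizer \cite{al}, so $\Phi$ is residually finite only if $G$ is.

We solve the embedding problem for these groups with no hypothesis on $G$ or on the characteristic. In Section \ref{sec:weights}, we attach norms to weights on the Cayley graph of $G$. In Section \ref{sec:local}, we study the effect of changing finitely many weights. In Section \ref{sec:rank}, we average over all weights to obtain an integer-valued rank function, and in Section \ref{sec:apps}, we apply it to group algebras. Appendix \ref{app} contains the linear algebra over valued division rings that we need. The rest of the introduction states the results precisely.

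\subsection{Embedding crossed products}

A \emph{crossed product} $D * \Phi$ is a $\Phi$-graded ring whose identity component is $D$ and whose component in each degree $\gamma \in \Phi$ contains a unit $\bar\gamma$. Our main result is proven in Section \ref{subsec:proofA}.

\begin{thmA}
Let $R$ be a normal subgroup of a free group $F$, and let $D$ be a division ring. Then every crossed product $D * (F/[R,R])$ embeds in a division ring.
\end{thmA}

\subsection{Group algebras of verbal extensions}

Since $D$ may be noncommutative, Theorem A passes to extensions of $F/[R,R]$ by many kinds of normal subgroups (see Theorem \ref{extensions}). For a variety of groups $\mathfrak{V}$, let $\mathfrak{V}(R)$ denote the smallest normal subgroup of $R$ with quotient in $\mathfrak{V}$. For solvable varieties, we obtain a complete answer (see Corollary \ref{verbal}).

\begin{thmB}
Let $R$ be a normal subgroup of a free group $F$, let $\mathfrak{V}$ be a nontrivial variety of solvable groups, and let $k$ be any field. Then $k[F/\mathfrak{V}(R)]$ embeds in a division ring if and only if $F/\mathfrak{V}(R)$ is torsion-free. In particular, $k[F/\gamma_c(R)]$ embeds in a division ring for all $c \ge 2$.
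\end{thmB}

The algebras that embed are of course domains and stably finite, whether or not $kG$ has either property.

\subsection{Ranks as densities of leading terms}\label{introrank}

A \emph{Sylvester rank function} on a ring $\Lambda$ assigns a nonnegative real number to each matrix over $\Lambda$ in such a way that
\begin{itemize}
\item[(S1)] zero matrices have rank $0$, and $\rk(1) = 1$,
\item[(S2)] $\rk(AB) \le \min(\rk A, \rk B)$,
\item[(S3)] $\rk \left(\begin{smallmatrix} A & 0 \\ 0 & B \end{smallmatrix}\right) = \rk A + \rk B$, and
\item[(S4)] $\rk \left(\begin{smallmatrix} A & C \\ 0 & B \end{smallmatrix}\right) \ge \rk A + \rk B$.
\end{itemize}
We use Malcolmson's form \cite{malcolmson} of a theorem of Cohn: if a Sylvester rank function takes integer values, then there is a homomorphism from $\Lambda$ to a division ring such that $\rk A$ is the rank of the image of $A$.

An element of $\Phi$ determines a flow in the Cayley graph of $G$ from $1$ to its image. Real weights on the edges therefore assign a size to each element of $\Phi$, and additional weights on the vertices break ties. For a matrix $A$ over $D * \Phi$, call a pair $(g,j)$ a \emph{leader} if some vector in the row space of $A$ has its largest term in column $j$ and over the vertex $g$. After some preliminary reductions, we may make the assumptions listed at the start of Section \ref{sec:weights}, and we then have the following (see Theorems \ref{integral} and \ref{sylvester}).

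\begin{thmC}
Choose the weights independently and uniformly from $[0,1]$, and let $\rk A$ be the expected number of leaders of $A$ over a given vertex. Then $\rk$ is an integer-valued Sylvester rank function on $D * \Phi$ that is positive on nonzero elements.
\end{thmC}

\subsection{The case of a finite quotient: an illustration}

The source of the integrality is easy to see when $G$ is finite and the ring is $k\Phi$. This case is not used later. Take a variable $t_e$ for each edge $e$. The translates of the rows of $A$ become vectors of Laurent polynomials in the $t_e$, with coordinates indexed by the pairs $(g,j)$. Let $W$ be their span over the field of rational functions, and let $\sigma$ be the Pl\"ucker vector of $W$, scaled to have coprime polynomial coordinates.

A term of $\sigma$ consists of a set $S$ of coordinates and a monomial $\prod t_e^{\varphi_e}$. As the entries of our vectors come from flows, the integer
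\begin{equation}\label{toy}
\kappa = \#\{ j \mid (v,j) \in S \} - \sum_{e \text{ entering } v} \varphi_e + \sum_{e \text{ leaving } v} \varphi_e
\end{equation}
is the same for all terms. By symmetry, it is also independent of the vertex $v$. Summing over $v$ gives $\dim W = \kappa |G|$. For the largest term of $\sigma$, the set $S$ is the set of leaders, so their density is the integer $\kappa$.

For infinite $G$, there is no Pl\"ucker vector. However, only finitely many translates of the rows involve a given edge. After dividing by the closed span of the others, we can define $\varphi_e$ as the derivative of the logarithm of a finite-dimensional volume. Identity \eqref{toy} survives. The zero-one law shows that $\kappa$ does not depend on the weights, and an expectation replaces the sum over $v$.

Several ingredients have a history. The description of $\Phi$ by flows is a form of the Magnus embedding \cite{magnus,dls}. Densities defined by random orders are familiar from entropy theory \cite{kieffer}, and the cancellation of the two sums in \eqref{toy} is the simplest case of the mass transport principle \cite{blps}. Convex functions attached to Dieudonn\'e determinants were studied by Friedl--L\"uck \cite{fl} and Kielak \cite{kielak}. For noncommutative $D$, we replace unique factorization with a computation of $G_0$, as was done for zero divisors in \cite{fs,klm}.

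We do not know whether the rank function of Theorem C is independent of the basis of $F$, or whether it is the von Neumann rank for complex group algebras.

\section{Flows, weights and leaders}\label{sec:weights}

In this section, we define the norms and leaders that appear in Theorem C. Until the end of Section \ref{subsec:sylvester}, we fix the following:
\begin{itemize}
\item a free group $F$ on a finite set $X$, and a nontrivial quotient $G = F/R$,
\item the groups $\Phi = F/[R,R]$ and $M = R/[R,R]$, with quotient map $\pi \colon \Phi \to G$,
\item the Cayley graph $\mc{G}$, with vertex set $G$ and edge set $E = G \times X$, where the edge $(g,x)$ has label $x$ and runs from $g$ to $g\pi(x)$,
\item a vertex $v \neq 1$, and
\item a countable division ring $D$ and a crossed product $\Lambda = D * \Phi$.
\end{itemize}
We also make the following assumption, which is removed in Section \ref{subsec:proofA}.
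\begin{itemize}
\item[$(*)$] Each edge of $\mc{G}$ shares its initial and terminal vertices with another edge, and $\mc{G}$ remains connected when any one vertex is deleted.
\end{itemize}
Modules are left modules, and matrices act on row vectors from the right.

\subsection{Flows on the Cayley graph}

A word in $X^{\pm 1}$ traces a path in $\mc{G}$ starting at $1$, and this path defines an integral $1$-chain. Since $R$ is the fundamental group of $\mc{G}$, the chain is zero if and only if the word lies in $[R,R]$. Each $\gamma \in \Phi$ thus has a well-defined chain $[\gamma]$, its \emph{flow}. We have
\begin{equation}\label{cocycle}
[\gamma\gamma'] = [\gamma] + \pi(\gamma)[\gamma'],
\end{equation}
and the boundary of $[\gamma]$ is the difference of the vertices $\pi(\gamma)$ and $1$. Taking flows identifies $M$ with the group of $1$-cycles.

As $M$ is torsion-free abelian, $D * M$ is an Ore domain. Let $K$ be its division ring of fractions, and set
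\[
V = K \otimes_{D * M} \Lambda.
\]
This is a countable left $K$-vector space with a right action of $\Lambda$. Given a lift $\gamma_g \in \Phi$ of each $g \in G$, let $\xi_{g,j} \in V^n$ be the vector with $\bar\gamma_g$ in position $j$ and zeros elsewhere. The $\xi_{g,j}$ form a $K$-basis of $V^n$, and the lines $K\xi_{g,j}$ do not depend on the lifts.

\subsection{Norms and leaders}

A \emph{weight} is a pair $\omega = (w,u)$ of bounded families of real numbers $w_e$ for $e \in E$ and $u_{g,j}$ for $g \in G$ and $1 \le j \le n$. We write $w(\gamma) = \sum_e w_e\, [\gamma](e)$. The restriction of this function to $M$ is a homomorphism, so
\[
\Bigl| \sum_{\mu \in M} d_\mu \bar\mu \Bigr| = \max_{d_\mu \neq 0}\ \exp w(\mu)
\]
is a multiplicative nonarchimedean absolute value on $D * M$. It extends to $K$. We give $V^n$ the norm
\[
\Bigl\| \sum_{g,j} k_{g,j}\xi_{g,j} \Bigr\| = \max_{g,j}\ |k_{g,j}| \exp\bigl(w(\gamma_g) + u_{g,j}\bigr),
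\]
which is independent of the lifts. Let $\wh{K}$ and $\wh{V}^n$ denote the completions. They depend on $w$. They do not depend on $u$, since changing $u$ gives an equivalent norm.

For a matrix $A$ over $\Lambda$ with rows $a_1, \ldots, a_m \in \Lambda^n$, let $W_A = V^m A \subseteq V^n$. This is the $K$-span of the vectors $\bar\gamma_g a_i$, which we call the \emph{translated rows}. Let $\supp A$ be the finite set of elements of $\Phi$ that occur in the entries of $A$.

\begin{definition}
A pair $(g,j)$ is a \emph{leader} of $A$ for $\omega$ if some vector in $W_A$ has a $(g,j)$-component of strictly greater norm than each of its other components. We write $\ell_g(A,\omega)$ for the number of $j$ such that $(g,j)$ is a leader.
\end{definition}

The condition on the vector is open, so $W_A$ may be replaced by its closure in $\wh{V}^n$. Since $W_A$ is countable, $\ell_g(A,\omega)$ is a Borel function of $\omega$.

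These norms have two symmetries. First, $G$ acts on weights by $(gw)_{ge} = w_e$ and $(gu)_{gh,j} = u_{h,j}$.

\begin{lemma}\label{translate}
Let $\gamma \in \Phi$ and $g = \pi(\gamma)$. Left multiplication by $\bar\gamma$ is a bijection of $V^n$ that preserves $W_A$ and is semilinear for conjugation by $\bar\gamma$ on $K$. For $k \in K$ and $y \in V^n$, we have
\[
|\bar\gamma k \bar\gamma^{-1}|_{g\omega} = |k|_\omega \quad\text{and}\quad \|\bar\gamma y\|_{g\omega} = \exp\bigl((gw)(\gamma)\bigr)\, \|y\|_\omega .
\]
In particular, $\ell_{gh}(A,g\omega) = \ell_h(A,\omega)$ for all $h \in G$.
\end{lemma}

\begin{proof}
Conjugation by $\bar\gamma$ preserves $D * M$, so it extends to $K$, and left multiplication extends to $V$. The formulas follow from \eqref{cocycle}, which gives $(gw)(\gamma\gamma') = (gw)(\gamma) + w(\gamma')$ and $[\gamma\mu\gamma^{-1}] = g[\mu]$ for $\mu \in M$.
\end{proof}

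For the second symmetry, let $\varepsilon_e \in \{0,\pm 1\}$ be the coefficient of $v$ in the boundary of the edge $e$. Let $E_v$ be the finite set of edges with $\varepsilon_e \neq 0$.

\begin{lemma}\label{gauge}
Let $s \in \R$. Replacing each $w_e$ by $w_e + s\varepsilon_e$ and each $u_{v,j}$ by $u_{v,j} - s$ changes neither the absolute value on $K$ nor the norm on $V^n$.
\end{lemma}

\begin{proof}
The sum $\sum_e \varepsilon_e [\gamma](e)$ is the coefficient of $v$ in the boundary of $[\gamma]$. Since $v \neq 1$, it is $1$ if $\pi(\gamma) = v$ and $0$ otherwise.
\end{proof}

\section{Varying finitely many weights}\label{sec:local}

In this section, we fix a matrix $A$ and establish the analogue of \eqref{toy}. We use the notions of $\eta$-orthogonal basis and of the volume $\vol$ of a linearly independent family from Section \ref{app:vol}. All determinants are Dieudonn\'e determinants \cite{dieudonne}.

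\subsection{Near and far rows}\label{subsec:nearfar}

Let $J$ be a set of edges of one of the following two types.
\begin{itemize}
\item[(I)] The set $J$ consists of one edge $e$. We set $G_J = G$, and we write $e$ for $J$ in subscripts.
\item[(II)] The set $J$ consists of all edges that meet $v$ and at most one other edge. We set $G_J = G - \{v\}$.
\end{itemize}
By $(*)$, we may choose the lifts $\gamma_g$ for $g \in G_J$ to have flows that vanish on $J$. The norms of the corresponding $\xi_{g,j}$ then do not involve the weights of the edges in $J$. In type (II), the lift $\gamma_v$ is arbitrary.

Let $M_J \subseteq M$ be the group of cycles that vanish on $J$. The quotient $M/M_J$ is free abelian of finite rank. Let $K_J$ be the division ring of fractions of $D * M_J$, and let $\wh{K}_J$ be its closure in $\wh{K}$. Conjugation by any $\bar\mu$ with $\mu \in M$ is an isometry of $K_J$, so we can form the crossed product
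\[
\mc{A}_J = \wh{K}_J * (M/M_J).
\]
The absolute value of an element of $K_J * (M/M_J)$ is the maximum of those of its homogeneous components, as one sees by clearing denominators. By continuity, $\mc{A}_J$ embeds in $\wh{K}$, and the same formula holds on $\mc{A}_J$. This ring is a Noetherian domain, and we let $\mc{L}_J \subseteq \wh{K}$ be its division ring of fractions.

Call a translated row $\bar\gamma_g a_i$ \emph{far} if $g \in G_J$ and $g[\gamma]$ vanishes on $J$ for all $\gamma \in \supp A$. All but finitely many translated rows are far. By \eqref{cocycle}, each group element that occurs in a far row has a flow that vanishes on $J$. A far row is therefore a $K_J$-linear combination of the $\xi_{h,j}$ with $h \in G_J$.

Choose a cofinite set $Z$ of far rows, and call the translated rows outside of $Z$ \emph{near}. We define three modules:
\begin{itemize}
\item $Q$ is the quotient of $\wh{V}^n$ by the closed $\wh{K}$-span of $Z$,
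\item $Q_J$ is the quotient of the closed $\wh{K}_J$-span of the $\xi_{h,j}$ with $h \in G_J$ by the closed $\wh{K}_J$-span of $Z$, and
\item $N_J$ is the free $\mc{A}_J$-module $(\mc{A}_J \otimes_{\wh{K}_J} Q_J) \oplus \bigoplus_{h \notin G_J,\, j} \mc{A}_J\, \xi_{h,j}$.
\end{itemize}
The first two carry the quotient norms. The near rows have coefficients in $D * M$, so they have images in $N_J$. Let $U_J$ be the intersection of $N_J$ with the $\mc{L}_J$-span of these images. It lies in a summand of $N_J$ of finite rank, so it is finitely generated.

\begin{lemma}\label{localdata}
The ring $\mc{A}_J$, the module $N_J$, and the images in $N_J$ of the near rows depend only on the restriction of $w$ to $E - J$. The natural map $\wh{K} \otimes_{\mc{A}_J} N_J \to Q$ is injective. It is isometric on $Q_J$, and it takes finite $\eta$-orthogonal families in $Q_J$ to $\eta$-orthogonal families over $\wh{K}$.
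\end{lemma}

\begin{proof}
The absolute value on $K_J$ and the norm used to define $Q_J$ do not involve $w_e$ for $e \in J$, and changing $u$ gives an equivalent norm. This proves the first statement. The vectors in $Z$ have no components over $G - G_J$, so these coordinates split off orthogonally from $Q$. The other statements now follow from Lemma \ref{basechange} for $\wh{K}_J \subseteq \wh{K}$.
\end{proof}

A linearly independent family in $\mc{L}_J \otimes N_J$ thus has a positive volume in $Q$. We may regard this volume as a function of $u$ and of the $w_e$ with $e \in J$.

\subsection{The slope along an edge}

Let $J = \{e\}$. By $(*)$, there is a $\mu \in M$ with $[\mu](e) = 1$. For $t = \bar\mu$, the ring $\mc{A}_e$ is the skew Laurent polynomial ring $\wh{K}_e[t^{\pm 1}]$, and $\log|t| - w_e$ does not depend on $w_e$. Set
\[
N_e^+ = \wh{K}_e[t] \otimes_{\wh{K}_e} Q_e \quad\text{and}\quad U_e^+ = U_e \cap N_e^+ .
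\]
The ring $\wh{K}_e[t]$ is left and right Euclidean, so $U_e^+$ is free of finite rank.

\begin{lemma}\label{slopes}
Fix all weights other than $w_e$.
\begin{enumerate}
\item[a.] Let $C$ be a nonsingular $r$-by-$r$ matrix over $\wh{K}_e[t]$ with entries of degree at most $d$. Then $\log|\det C|$ is a convex function of $w_e$ with slopes in $[0,rd]$. It is constant if $C$ is invertible over $\wh{K}_e[t]$.
\item[b.] Let $y$ be a family of $r$ linearly independent elements of $N_e^+$ of degree at most $d$. Then $\log\vol(y)$ is a convex function of $w_e$ with slopes in $[0,rd]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Elementary row operations make $C$ triangular. Hence $|\det C| = |f|$ for all $w_e$, where $f \in \wh{K}_e[t]$ is the product of the diagonal entries. This polynomial is constant if $C$ is invertible. The function $\log|f|$ is a maximum of affine functions of $w_e$ with nonnegative slopes, the largest of which is $\deg f$. By Lemma \ref{volume}(a), the number $|\det C|$ is at most the product of the supremum norms of the rows of $C$. Letting $w_e$ tend to infinity, we find that $\deg f \le rd$.

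For part b, write $y$ in terms of an $\eta$-orthogonal basis of a finite-dimensional subspace of $Q_e$. By Lemmas \ref{localdata} and \ref{volume}(b), the function $\log\vol(y)$ is within $r\log\eta$ of a maximum of functions $\log|\det C| + \text{constant}$, where $C$ runs over the nonsingular maximal square submatrices of the coordinate matrix. Apply part a and let $\eta$ tend to $1$.
\end{proof}

\begin{definition}
The \emph{slope} $\varphi_e(\omega)$ is the right derivative of $\log\vol(b)$ with respect to $w_e$, where $b$ is a basis of $U_e^+$.
\end{definition}

\begin{proposition}\label{slopeprops}
The slopes have the following properties.
\begin{enumerate}
\item[a.] The number $\varphi_e(\omega)$ is independent of the choices of $b$, $t$, $Z$ and the lifts $\gamma_g$.
\item[b.] The function $\varphi_e$ is bounded.
\item[c.] We have $\varphi_{ge}(g\omega) = \varphi_e(\omega)$ for all $g \in G$.
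\item[d.] The function $\varphi_e$ is Borel.
\end{enumerate}
\end{proposition}

\begin{proof}
For part a, a change of $t$ or of the lifts multiplies these by elements of $K_e^\times$, which has no effect on $N_e^+$ or $U_e^+$. A change of $b$ multiplies the volume by a factor independent of $w_e$, by Lemmas \ref{volume}(a) and \ref{slopes}(a).

It remains to consider removing one row $z$ from $Z$. If $z$ lies in the closed $\wh{K}_e$-span of the others, nothing changes. Otherwise, the old $Q_e$ and $Q$ are the quotients of the new ones by the lines through $z$, and the new $U_e^+$ is the preimage of the old. It has a basis consisting of $z$ followed by lifts of $b$. The volume is thereby multiplied by the norm of $z$ in the new $Q$, which is independent of $w_e$ by Lemma \ref{localdata}.

For part b, take $Z$ to consist of all far rows. Let $l$ be an upper bound for the absolute values of the coefficients of $[\gamma]$ for $\gamma \in \supp A$. Choose a maximal independent family of near rows and multiply it by $t^l$. This gives a family $y$ of $r$ elements of $U_e^+$ of degree at most $2l$, where $r$ is at most the number of near rows. Write $y = Cb$ with $C$ a matrix over $\wh{K}_e[t]$. Then
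\begin{equation}\label{content}
\log\vol(y) = \log|\det C| + \log\vol(b).
\end{equation}
Both terms on the right are nondecreasing in $w_e$, so $0 \le \varphi_e \le 2lr$ by Lemma \ref{slopes}.

For part c, use $(*)$ to choose a lift $\gamma$ of $g$ with $[\gamma](ge) = 0$. Multiplication by $\bar\gamma$ carries the data for $e$ and $\omega$ to a valid choice of data for $ge$ and $g\omega$. By Lemma \ref{translate}, it scales all norms by a factor that does not involve $(gw)_{ge} = w_e$.

For part d, we again take $Z$ to consist of all far rows. Since $K$ is countable, the distance from a vector in $V^n$ to the span of a fixed subset of $V^n$ is a Borel function of $\omega$. Among the finitely many $\xi_{g,j}$ that occur in near rows, choose the lexicographically first maximal family that is independent in $Q_e$. Choose the family $y$ of part b by the same rule. These choices are Borel in $\omega$ and independent of $w_e$, and $\vol(y)$ is Borel.

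Call a function $\omega \mapsto a(\omega) \in \wh{K}_e$ Borel if it is a pointwise limit of $K_e$-valued Borel functions. Such functions have Borel absolute values. They are preserved by ring operations, by inversion where nonzero, by conjugation by $t$, and by gluing along countable Borel partitions. The coordinates of each of our $\xi_{g,j}$ in the chosen independent family are Borel in this sense. Indeed, they are the limits as $q \to \infty$ of the first tuples, in a fixed enumeration of tuples over $K_e$, that approximate $\xi_{g,j}$ in $Q_e$ to within $1/q$.

Thus $y$ has a coordinate matrix over $\wh{K}_e[t]$ with Borel coefficients. The Euclidean algorithm, applied to its columns, brings it to the form $(C \ \ 0)$ with $C$ triangular, and then $y = Cb$ for a basis $b$ of $U_e^+$. The coefficients of $C$ are Borel and independent of $w_e$. By \eqref{content}, the function $\log\vol(b)$ is Borel, and so is its right derivative.
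\end{proof}

\subsection{The balance at a vertex}

We can now compare the slopes along the edges at $v$ with the number of leaders over $v$.

\begin{proposition}\label{balance}
Let $J$ be of type (II), and fix the restriction of $w$ to $E - J$. There is an integer $\kappa$, depending only on this restriction, with the following property. Fix arbitrary values for all remaining weights except the $w_e$ with $e \in E_v$ and the $u_{v,j}$. Then, for Lebesgue almost all values of the latter weights, we have
\[
\ell_v(A,\omega) = \kappa + \sum_{e \in E_v} \varepsilon_e\, \varphi_e(\omega).
\]
\end{proposition}

\begin{proof}
Let $y = (y_1, \ldots, y_r)$ be a maximal independent family of near rows in $N_J$. Then
\[
T = U_J \Big/ \sum_i \mc{A}_J\, y_i
\]
is a finitely generated torsion $\mc{A}_J$-module. Let $\delta \in \mc{L}_J^\times$ be the element attached to $T$ by Lemma \ref{order}, and set
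\[
\Theta = \log\vol(y) - \log|\delta|.
\]
By Lemma \ref{localdata}, we can choose $y$ and $\delta$ knowing only the restriction of $w$ to $E - J$. We compute the partial derivatives of $\Theta$.

First, let $e \in E_v$. Let $L \subseteq \wh{K}_e$ be the division ring of fractions of $\wh{K}_J * (M_e/M_J)$. With $t$ as in the previous subsection, $\mc{B} = L[t^{\pm 1}]$ is an Ore localization of $\mc{A}_J$. Choose a lift of $v$ whose flow vanishes on $e$, and let $\xi'_{v,j}$ be the resulting basis vectors. They differ from the $\xi_{v,j}$ by a unit of $D * M$. Hence the $L$-vector space
\[
Y = (L \otimes_{\wh{K}_J} Q_J) \oplus \bigoplus_j L\,\xi'_{v,j}
\]
satisfies $\mc{B} \otimes_L Y = \mc{B} \otimes_{\mc{A}_J} N_J$.

Let $b$ be an $L[t]$-basis of the intersection of $L[t] \otimes_L Y$ with the $\mc{L}_J$-span of $y$. Finitely generated torsion-free $L[t]$-modules are free, so $b$ is part of a basis of $L[t] \otimes_L Y$. This has two consequences.
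\begin{itemize}
\item The family $b$ is a $\mc{B}$-basis of $\mc{B} \otimes U_J$. So $y = Cb$ for a square matrix $C$ over $\mc{B}$ with cokernel $\mc{B} \otimes T$.
\item The family $b$ computes $\varphi_e$. To see this, note that the rows in $Z$ are also far for $\{e\}$, so we may use the same $Z$ to define $Q_e$. The map $\wh{K}_e \otimes_L Y \to Q_e$ is injective by Lemma \ref{basechange}. Thus $b$ is a basis of a direct summand of $N_e^+$ that has the same span over $\mc{L}_e$ as the near rows, and this summand must be $U_e^+$.
\end{itemize}
By Lemma \ref{order}, we have $\det C = \delta\, c\, t^{\nu_e}$ in the abelianization of $\mc{L}_J^\times$, for some $c \in L^\times$ and $\nu_e \in \Z$. Again, $b$, $c$ and $\nu_e$ can be chosen knowing only the restriction of $w$ to $E - J$. Lemma \ref{volume}(a) gives
\[
\Theta = \log|c| + \nu_e \log|t| + \log\vol(b).
\]
As $|c|$ does not depend on $w_e$, the right derivative of $\Theta$ with respect to $w_e$ is $\nu_e + \varphi_e$. By Proposition \ref{slopeprops}(b), the function $\Theta$ is Lipschitz in $w_e$, uniformly in the other variables.

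Next, consider the variable $u_{v,j}$, on which $|\delta|$ does not depend. The space $Q$ is the orthogonal sum of $\wh{K}\xi_{v,j}$ and a space $Q'$ whose norm does not involve $u_{v,j}$. Let $P$ be the $\wh{K}$-span of $y$ in $Q$. It is closed, so its preimage in $\wh{V}^n$ is the closure of $W_A$. Therefore $(v,j)$ is a leader if and only if $P$ contains a vector $\xi_{v,j} + z$ with $z \in Q'$ and $\|z\| < \|\xi_{v,j}\|$.

If $P \subseteq Q'$, then $(v,j)$ is not a leader, and $\Theta$ is independent of $u_{v,j}$. Otherwise, let $\beta \ge 0$ be the infimum of $\|z\|$ over the $z \in Q'$ with $\xi_{v,j} + z \in P$. Compute the volume using a basis of $P \cap Q'$ followed by one such vector. By Lemma \ref{volume}(a), we find that $\vol(y)$ is $\max(\|\xi_{v,j}\|, \beta)$ times a factor independent of $u_{v,j}$. In both cases, $\Theta$ is $1$-Lipschitz in $u_{v,j}$. Where the derivative exists, it is $1$ if $(v,j)$ is a leader and $0$ if not.

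We have shown that $\Theta$ is a Lipschitz function of the $w_e$ for $e \in E_v$ and the $u_{v,j}$. By Rademacher's theorem, it is differentiable almost everywhere. By Lemma \ref{gauge}, at each point of differentiability we have
\[
\sum_j \frac{\partial\Theta}{\partial u_{v,j}} = \sum_{e \in E_v} \varepsilon_e \frac{\partial\Theta}{\partial w_e}.
\]
This is the desired identity, with $\kappa = \sum_{e \in E_v} \varepsilon_e \nu_e$.
\end{proof}

\section{The rank function}\label{sec:rank}

We now choose the weights at random. For $c = (c_1, \ldots, c_n) \in \R^n$, let $\E_c$ denote expectation when all weights are independent, each $w_e$ is uniform on $[0,1]$, and each $u_{g,j}$ is uniform on $[c_j, c_j+1]$. These distributions are $G$-invariant.

\subsection{Integrality}

\begin{theorem}\label{integral}
For every matrix $A$ over $\Lambda$, the number $\rk A = \E_c\, \ell_g(A,\omega)$ is an integer that depends on neither $g$ nor $c$.
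\end{theorem}

\begin{proof}
By Lemma \ref{translate}, we may take $g = v$. Consider the bounded Borel function
\[
\chi(\omega) = \ell_v(A,\omega) - \sum_{e \in E_v} \varepsilon_e\, \varphi_e(\omega).
\]
Let $J$ be of type (II). By Proposition \ref{balance} and Fubini's theorem, $\chi$ agrees almost surely with an integer-valued function of the restriction of $w$ to $E - J$, and this function is the same for all $c$.

Every edge lies in some such $J$. So $\chi$ is almost surely unchanged by averaging over $u$ or over any one $w_e$, and hence over any finite number of the $w_e$. By Kolmogorov's zero-one law, $\chi$ is almost surely equal to a constant $\kappa \in \Z$. This constant is independent of $c$, as the distribution of $w$ is.

By Proposition \ref{slopeprops}(c), the expectation $\E_c\,\varphi_e$ depends only on the label of $e$. The set $E_v$ consists of one edge entering $v$ and one edge leaving $v$ for each label with nontrivial image in $G$. The expected slopes therefore cancel in pairs, and $\E_c\,\ell_v(A,\omega) = \kappa$.
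\end{proof}

\subsection{The Sylvester axioms}\label{subsec:sylvester}

The freedom to vary $c$ lets us give priority to any block of columns, and this yields the axioms of Section \ref{introrank}.

\begin{theorem}\label{sylvester}
The function $\rk$ is a Sylvester rank function on $\Lambda$, and $\rk(a) = 1$ for every nonzero $a \in \Lambda$.
\end{theorem}

\begin{proof}
Axiom (S1) is clear. So is (S3), since the leaders of a block diagonal matrix are those of its blocks.

We make an observation about an arbitrary block matrix $(A_1 \ A_2)$. Add a number $s$ to all of the weights $u_{g,j}$ in the first block. This does not change the leaders of $A_1$. Each $y_1 \in W_{A_1}$ extends to a vector $(y_1,y_2) \in W_{(A_1 \ A_2)}$, so each leader of $A_1$ is a leader of $(A_1 \ A_2)$ for all sufficiently large $s$. By Fatou's lemma, the expected number of leaders over $v$ in the first block has lower limit at least $\rk A_1$ as $s \to \infty$. The same holds with the roles of the blocks reversed.

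For (S4), apply the observation to the first block of columns of $\left(\begin{smallmatrix} A & C \\ 0 & B \end{smallmatrix}\right)$. For every $s$, each leader of $B$ is a leader in the second block. The expected total number of leaders over $v$ is independent of $s$ by Theorem \ref{integral}, so it is at least $\rk A + \rk B$.

For (S2), the inclusion $W_{AB} \subseteq W_B$ gives $\rk(AB) \le \rk B$. Our observation gives $\rk(AB) \le \rk(A \ \ AB)$, so it suffices to show that $\rk(A \ \ AB) \le \rk A$. We have
\[
W_{(A \ AB)} = \{ (y,yB) \mid y \in W_A \}.
\]
Let $l$ be an upper bound for $\sum_e |[\gamma](e)|$ for $\gamma \in \supp B$. When all weights lie in $[0,1]$, equation \eqref{cocycle} gives $\|yB\| \le \exp(l+1)\|y\|$. If we now add $l+2$ to the weights $u_{g,j}$ in the first block, then every leader of $(A \ \ AB)$ lies in that block and is a leader of $A$. The inequality follows from Theorem \ref{integral}.

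Finally, let $a \in \Lambda$ be nonzero. The $u_{g,1}$ are independent and continuously distributed, so the nonzero components of $a \in V$ almost surely have distinct norms. Some pair $(g,1)$ is therefore a leader with positive probability. Thus $0 < \rk(a) \le 1$, and $\rk(a)$ is an integer.
\end{proof}

\subsection{The embedding theorem}\label{subsec:proofA}

We now drop the standing assumptions of Section \ref{sec:weights}.

\begin{proof}[Proof of Theorem A]
Under those assumptions, Theorems \ref{integral} and \ref{sylvester} and Malcolmson's theorem give a homomorphism from $\Lambda$ to a division ring under which each nonzero element has rank $1$. It is therefore injective. We reduce the general case to this one.

A ring embeds in a division ring if all of its finitely generated subrings do, as one sees by taking an ultraproduct. Let $F_0$ be generated by a finite subset of a basis of $F$, and set $R_0 = F_0 \cap R$. The Cayley graph of $F_0/R_0$ is a subgraph of that of $F/R$, so the description by flows shows that $F_0 \cap [R,R] = [R_0,R_0]$. Any finite subset of $\Lambda$ thus lies in a subring $D_0 * (F_0/[R_0,R_0])$. Here $D_0$ is a countable division subring of $D$ that contains the relevant coefficients and factor set and is normalized by the $\bar\gamma$ for $\gamma \in F_0/[R_0,R_0]$. So we may suppose that $F$ has a finite basis $X$ and that $D$ is countable. If $R = F$, then $\Lambda$ is an Ore domain, so we may also suppose that $G \neq 1$.

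It remains to arrange $(*)$. Let $X_1$ consist of two copies of the set of words of length $1$ or $2$ in $X^{\pm 1}$. Let $F_1$ be free on $X_1$, let $R_1$ be the preimage of $R$ under the evident map $F_1 \to F$, and set $\Phi_1 = F_1/[R_1,R_1]$. Every edge of the new Cayley graph of $G$ is doubled. A simple path in the old graph can bypass any of its interior vertices by using a word of length $2$. Hence the new graph satisfies $(*)$.

The inclusion of $X$ in $X_1$ induces a homomorphism $\Phi \to \Phi_1$ that is a section of the quotient map $q \colon \Phi_1 \to \Phi$. Writing $\Lambda_\gamma$ for the homogeneous components of $\Lambda$, consider the subring
\[
\bigoplus_{\gamma \in \Phi_1} \Lambda_{q(\gamma)}\, \gamma
\]
of the group ring $\Lambda[\Phi_1]$. It is a crossed product $D * \Phi_1$, so it embeds in a division ring. The section embeds $\Lambda$ in it.
\end{proof}

\section{Applications to group algebras}\label{sec:apps}

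In this section, $k$ is a field and $R$ is an arbitrary normal subgroup of a free group $F$.

\subsection{Extensions of free abelianized extensions}

\begin{theorem}\label{extensions}
Let $\Gamma$ be a group with a normal subgroup $N$ such that $\Gamma/N \cong F/[R,R]$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $N$ is torsion-free and elementary amenable,
\item[(ii)] $N$ is bi-orderable, or
\item[(iii)] $N$ is locally indicable and $k$ has characteristic zero.
\end{itemize}
Then $k\Gamma$ embeds in a division ring.
\end{theorem}

\begin{proof}
We claim that $kN$ embeds in a division ring $D$, generated by $kN$, to which every automorphism of $N$ extends. In case (i), the ring $kN$ is an Ore domain \cite{klm}, and we take its ring of fractions. In cases (ii) and (iii), the ring $kN$ has a Hughes-free division ring of fractions, by the Malcev--Neumann construction and by \cite{jl}, respectively. Hughes \cite{hughes} proved that such a division ring is unique up to isomorphism over $kN$. Composition with an automorphism of $N$ preserves Hughes-freeness, so the claim follows.

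The extended automorphisms are unique, as $kN$ generates $D$. Now $k\Gamma$ is a crossed product $kN * (\Gamma/N)$, described by a factor set and by the automorphisms of conjugation by coset representatives. By uniqueness, the identities that these satisfy continue to hold on $D$. They therefore define a crossed product $D * (\Gamma/N)$ containing $k\Gamma$, and Theorem A applies.
\end{proof}

\subsection{Verbal and central extensions}

\begin{corollary}\label{verbal}
Let $\mathfrak{V}$ be a nontrivial variety of solvable groups. Then $k[F/\mathfrak{V}(R)]$ embeds in a division ring if and only if $F/\mathfrak{V}(R)$ is torsion-free. Moreover, $k[F/\gamma_c(R)]$ embeds in a division ring for every $c \ge 2$.
\end{corollary}

\begin{proof}
A nontrivial element of finite order gives rise to a zero divisor. Conversely, suppose that $F/\mathfrak{V}(R)$ is torsion-free. If $R \neq 1$, then $R/\mathfrak{V}(R)$ is a nontrivial torsion-free group in $\mathfrak{V}$. So $\mathfrak{V}$ contains $\Z$, and hence all abelian groups. Thus $\mathfrak{V}(R) \subseteq [R,R]$, which also holds if $R = 1$. The group $N = [R,R]/\mathfrak{V}(R)$ is torsion-free and solvable, so case (i) of Theorem \ref{extensions} applies.

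For the last statement, take $N = [R,R]/\gamma_c(R)$. This is a subgroup of a free nilpotent group, so case (i) applies again.
\end{proof}

\begin{example}
For $c \ge 2$, the torsion elements of the free central extension $F/[\gamma_c(R),F]$ lie in the central subgroup $\gamma_c(R)/[\gamma_c(R),F]$, so they form a normal subgroup. Let $\Gamma$ be the quotient by it. The kernel of $\Gamma \to F/[R,R]$ is torsion-free and nilpotent, so $k\Gamma$ embeds in a division ring.
\end{example}

\begin{example}
Let $H$ be any group such that $kH$ embeds in a division ring $D$. Then $k[H \times F/[R,R]]$ lies in the group ring of $F/[R,R]$ over $D$, so it also embeds in a division ring. By induction, Malcev's problem has a positive answer for all subgroups of finite products of free abelianized extensions.
\end{example}

\appendix
\section{Linear algebra over division rings}\label{app}

The facts in Section \ref{app:vol} are standard over fields. We include proofs to show that commutativity plays no role.

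\subsection{Norms and volumes}\label{app:vol}

Let $L$ be a division ring that is complete for a nonarchimedean absolute value, possibly trivial. Norms on $L$-vector spaces are ultrametric and satisfy $\|ay\| = |a|\|y\|$. For $\eta \ge 1$, a family of nonzero vectors $y_i$ is \emph{$\eta$-orthogonal} if
\[
\Bigl\|\sum_i a_i y_i\Bigr\| \ge \eta^{-1}\max_i \|a_i y_i\|
\]
for all $a_i \in L$.

\begin{lemma}\label{orthogonal}
Let $Y$ be a finite-dimensional subspace of a normed space $Q$, and let $\eta > 1$. Then $Y$ is complete and has an $\eta$-orthogonal basis. If $Q$ has a dense subspace of countable dimension, then every linear functional on $Y$ extends to $Q$ with its norm multiplied by at most $\eta$.
\end{lemma}

\begin{proof}
Let $Y_0$ be a closed subspace, let $y \notin Y_0$, and let $\eta_0 > 1$. After changing $y$ by an element of $Y_0$, we have $\|y\| \le \eta_0 \dist(y,Y_0)$. Then $\|ay + z\| \ge \eta_0^{-1}\max(\|ay\|,\|z\|)$ for all $a \in L$ and $z \in Y_0$. The first statement follows by induction on the dimension.

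The same inequality shows that extending a functional from $Y_0$ to $Y_0 + Ly$ by zero on $y$ multiplies its norm by at most $\eta_0$. Repeat this countably many times, with constants whose product is at most $\eta$, and extend by continuity.
\end{proof}

For a countable set $I$ and positive numbers $\rho_i$, let $c_0(L)$ be the completion of $\bigoplus_{i \in I} L$ for the norm $\max_i |a_i|\rho_i$.

\begin{lemma}\label{basechange}
Let $L \subseteq L'$ be an isometric inclusion of complete valued division rings, and let $Z$ be a subset of $c_0(L)$. Let $Q$ and $Q'$ be the quotients of $c_0(L)$ and $c_0(L')$ by the closed spans of $Z$ over $L$ and $L'$. Then $Q \to Q'$ is isometric, and it takes finite $\eta$-orthogonal families to $\eta$-orthogonal families over $L'$. In particular, $L' \otimes_L Q \to Q'$ is injective.
\end{lemma}

\begin{proof}
Let $y_1, \ldots, y_r \in Q$ be $\eta$-orthogonal, and let $\eta' > \eta$. By Lemma \ref{orthogonal}, the $j$th coordinate functional extends to a functional on $Q$ of norm at most $B = \eta'/\|y_j\|$. On $c_0(L)$, it has the form $(a_i) \mapsto \sum_i a_i\lambda_i$ with $|\lambda_i| \le B\rho_i$. The same formula defines a functional on $c_0(L')$ of norm at most $B$ that vanishes on $Z$. Hence
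\[
|a_j|\,\|y_j\|_Q \le \eta' \Bigl\| \sum_i a_i y_i \Bigr\|_{Q'}
\]
for all $a_1, \ldots, a_r \in L'$. Let $\eta'$ tend to $\eta$. The map $Q \to Q'$ does not increase norms, so the case $r = \eta = 1$ shows that it is isometric. The general case then gives the second statement. The last follows from the existence of $\eta$-orthogonal bases.
\end{proof}

The \emph{volume} of a linearly independent family $y = (y_1, \ldots, y_r)$ in a normed space is the positive number
\[
\vol(y) = \prod_{i=1}^r \dist(y_i,\ Ly_1 + \cdots + Ly_{i-1}).
\]
The absolute value factors through the abelianization of $L^\times$, so $|\det C|$ is defined for $C \in \mathrm{GL}_r(L)$. We set it equal to $0$ for singular $C$.

\begin{lemma}\label{volume}
Let $y$ be a family of $r$ linearly independent vectors.
\begin{enumerate}
\item[a.] We have $\vol(Cy) = |\det C|\vol(y)$ for all $C \in \mathrm{GL}_r(L)$.
\item[b.] If the ambient space is $L^d$ with the norm $\max_i |a_i|\rho_i$, then
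\[
\vol(y) = \max_{S}\ |\det y_S| \prod_{i \in S}\rho_i ,
\]
where $y_S$ is the submatrix of $y$ on a set $S$ of $r$ columns.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a is clear for lower triangular $C$, so it suffices to treat the exchange of two adjacent vectors. After dividing by the span of the earlier vectors, we must show that
\[
\dist(z,Lz')/\|z\| = \dist(z',Lz)/\|z'\|.
\]
Both sides are at most $1$. If $\|z - az'\| < \|z\|$, then $\|az'\| = \|z\|$, and so $\|z - az'\|/\|z\| = \|z' - a^{-1}z\|/\|z'\|$. This gives one inequality, and the other follows by symmetry.

For part b, projection to the coordinates in $S$ does not increase distances. By part a, each term on the right is therefore at most $\vol(y)$. Both sides are unchanged if we add a multiple of one vector to another. Choose a coordinate at which $y_1$ attains its norm and clear it from the later vectors, then do the same for $y_2$, and so on. For the set $S$ of chosen coordinates, $y_S$ is triangular after reordering its columns. The corresponding term is $\prod_i \|y_i\|$, which is at least $\vol(y)$.
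\end{proof}

\subsection{Orders of torsion modules}

We use two results from $K$-theory. First, let $\mc{A}$ be a Noetherian domain with division ring of fractions $\mc{L}$, and let $\mc{T}_{\mc{A}}$ be the category of finitely generated torsion $\mc{A}$-modules. There is an exact localization sequence \cite[Section 5]{quillen}
\[
G_1(\mc{A}) \to K_1(\mc{L}) \xrightarrow{\partial} K_0(\mc{T}_{\mc{A}}) \to G_0(\mc{A}) \to K_0(\mc{L}) = \Z.
\]
The determinant identifies $K_1(\mc{L})$ with the abelianization of $\mc{L}^\times$. With a suitable choice of sign, $\partial(\det C) = [\coker C]$ for every nonsingular square matrix $C$ over $\mc{A}$.

Second, if $\mc{A}$ is a crossed product of a division ring with a free abelian group of finite rank, then $G_0(\mc{A})$ is generated by $[\mc{A}]$. This twisted form of Grothendieck's theorem is a special case of Moody's induction theorem \cite{moody}.

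\begin{lemma}\label{order}
Let $\mc{A} = D_0 * H$, where $D_0$ is a division ring and $H$ is free abelian of finite rank. Let $\mc{L}$ be its division ring of fractions, and let $T$ be a finitely generated torsion $\mc{A}$-module. Then there exists $\delta \in \mc{L}^\times$ with the following property.

Let $H = H' \oplus \Z\tau$ be any decomposition, let $L$ be the division ring of fractions of $D_0 * H'$, and set $t = \bar\tau$ and $\mc{B} = L[t^{\pm 1}]$. If $C$ is a square matrix over $\mc{B}$ with cokernel $\mc{B} \otimes_{\mc{A}} T$, then $\det C = \delta\, c\, t^\nu$ in $K_1(\mc{L})$ for some $c \in L^\times$ and $\nu \in \Z$.
\end{lemma}

\begin{proof}
The map $G_0(\mc{A}) \to \Z$ is an isomorphism, so $\partial$ is surjective. Hence $[T] = [\mc{A}/\mc{A}a] - [\mc{A}/\mc{A}b]$ in $K_0(\mc{T}_{\mc{A}})$ for some nonzero $a, b \in \mc{A}$. Set $\delta = ab^{-1}$.

The Ore localization $\mc{B}$ is flat over $\mc{A}$, so $[\coker C] = [\mc{B}/\mc{B}a] - [\mc{B}/\mc{B}b]$ in $K_0(\mc{T}_{\mc{B}})$. By the localization sequence for $\mc{B}$, the element $\delta^{-1}\det C$ comes from $G_1(\mc{B})$. Since $\mc{B}$ is Euclidean, we have $G_1(\mc{B}) = K_1(\mc{B})$, and this group is generated by the units of $\mc{B}$. These are the elements $ct^\nu$.
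\end{proof}

\end{document}
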